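\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\claim}[2]{\medskip\noindent\textbf{#1.} \emph{#2}\medskip}

\begin{document}

\title{Random changes of flow topology in two dimensional turbulence
occur on the viscous time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the two dimensional (2D) stochastic Navier Stokes (SNS) equations
on a nearly square torus, when the viscosity $\nu$ and the power of the force
vanish together. Random switches between dipoles and unidirectional flows have
been observed numerically in this model. We prove, without truncation, that
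they persist as $\nu\to0$, and we find the exponent of their time scale. For any
smooth enough force that excites all modes with at most algebraic decay, the
mean time spent in the condensed regime before a switch is $\nu^{-1+o(1)}$ in
both directions, and the stationary weights of the two states agree up to a
factor $\nu^{o(1)}$. Under an explicit condition on the mean forcing wave
number, the full mean switching time is $\nu^{-1+o(1)}$. An Arrhenius law in the
Reynolds number is thereby excluded.
\end{abstract}

\maketitle

Geophysical and laboratory flows often keep one large scale pattern for a great
many turnover times and then exchange it abruptly for another. Examples are the
transitions between zonal and blocked flows in rotating tanks \cite{Weeks}, the
reversals of a confined 2D circulation \cite{Sommeria}, and the changes in the
number of jets in barotropic turbulence \cite{BRS}. In each case one would like
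to know the waiting time and its dependence on the Reynolds number.

The simplest setting for this question is due to Bouchet and Simonnet
\cite{BS}. They computed the low energy bifurcation between unidirectional flows
and dipoles among entropy maximizers of the 2D Euler equation. They then
observed numerically that the SNS equations switch between the two, after a time
of order $1/\nu$. Much longer simulations \cite{Xu} have since found lifetimes
that, in viscous units, grow about exponentially with the Reynolds number. Which
behavior survives in the inertial limit?

In this letter we prove that, when all modes are forced, the time scale of the
switches is $\nu^{-1+o(1)}$. The two states are arbitrarily small neighborhoods
of exact, stable, steady Euler flows. The proof steers the flow with invariants
of the Euler equation, on which the fast inertial dynamics has no effect. This
is enough to go from a dipole to a unidirectional flow. It is not enough in the
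other direction, because the steering stalls on a unidirectional saddle. There
we use the hydrodynamic instability of the saddle.

Earlier theory is of two kinds. The first modifies the equations. For Galerkin
truncations, Bedrossian and Liss \cite{BL} proved lower bounds on the stationary
density that are uniform in $\nu$, and a relaxation time of order $1/\nu$. Their
constants depend on the truncation, which also destroys the Casimirs that
stabilize dipoles. Other works treat low dimensional models \cite{Beck},
randomly stirred truncations \cite{SW}, or Langevin dynamics with a modified
dissipation \cite{BLZ}. The second kind concerns the full equations. At fixed
$\nu$ they are ergodic and irreducible \cite{KS,HM,AS}, but the arguments use
rare realizations of the force, and the resulting bounds degenerate exponentially
as $\nu\to0$ (see the discussion in \cite{BL}). The limits of the stationary
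measures are invariant for the Euler equation \cite{Kuksin,KS,GSV}, but these
results do not say which steady flows are visited, or when. To our knowledge no
polynomial bound on the switching time was known for the full equations.

On the torus $(0,2\pi\delta)\times(0,2\pi)$ the SNS equations read
\begin{equation}
d\omega+\bv\cdot\nabla\omega\,dt=\nu\Delta\omega\,dt+\eps\sqrt{2\nu}\,dW,\qquad
\bv=\mathbf e_z\times\nabla\psi,\qquad \psi=-G\omega,
\label{sns}
\end{equation}
where $\omega$ has zero mean and $G=(-\Delta)^{-1}$. The model of \cite{BS}
without Rayleigh friction is $\eps=1$. We keep $\eps$ because
$R^{-1}\omega(t/R)$ solves (\ref{sns}) with parameters $(\nu/R,\eps/R)$. This
scaling leaves the viscous time $\nu t$ unchanged. We write $\av{\cdot}$ for the
spatial mean, $\|\cdot\|_p$ for the associated norms, $\|\cdot\|=\|\cdot\|_2$,
and $E=\av{\omega G\omega}/2$ for the energy. For $1<\delta<\sqrt3$ the three
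smallest eigenvalues of $-\Delta$ are $\lambda_1=\delta^{-2}$, $\lambda_2=1$ and
$\lambda_3=1+\delta^{-2}$. The first two eigenspaces are spanned by the
translates of $e_1=\sqrt2\cos(x/\delta)$ and $e_2=\sqrt2\cos y$.

The force is $W=\sum b_\bk\beta_\bk(t)e_\bk$, where $\{e_\bk\}$ is the real
orthonormal Fourier basis and the $\beta_\bk$ are independent Brownian motions.
It is homogeneous, $b_\bk=b_{-\bk}$, and for some $m>0$
\begin{equation}
\sum|\bk|^4b_\bk^2<\infty,\qquad b_\bk\ge c|\bk|^{-m}.
\label{force}
\end{equation}
Any band limited force satisfies (\ref{force}) once an arbitrarily weak tail is
added. We put $B_0=\sum b_\bk^2/|\bk|^2$ and $B_1=\sum b_\bk^2$, so that
$B_1/B_0$ is the mean square forcing wave number. For each $\omega_0\in L^2$,
(\ref{sns}) has a unique solution in $C_tL^2\cap L^2_{t,\rm loc}W^{1,2}$,
determined by the path of $W$. It is a strong Markov process and has a
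stationary measure $\PP_S$ \cite{KS}. Positive constants $c,C$ never depend on
$\nu$ or $\eps$.

We describe steady flows through Euler invariants of the form
\begin{equation}
H(\omega)=\av{s(\omega)}+\varphi(E),\qquad
H'(\omega)=s'(\omega)-\av{s'(\omega)}+\varphi'(E)G\omega,
\label{H}
\end{equation}
as in \cite{EHT}. Here $s$ is smooth, $s(0)=s'(0)=0$, $s''\ge c$, all derivatives
of $s$ of order at least two are bounded, and $\varphi$ is a polynomial that is
bounded below. The sublevel sets of $H$ are bounded in $L^2$, and the gradient
$H'$ is Lipschitz on them. Critical points satisfy
$s'(\omega)=\varphi'(E)\psi+{\rm const}$, so they are smooth steady Euler flows.
Since $G$ is compact and $(s')^{-1}$ is Lipschitz, a bounded sequence with
$H'\to0$ has a convergent subsequence. We call this property (PS). By uniform
convexity of $s$, minimizing sequences also have convergent subsequences. The
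low sublevel sets thus shrink to the set of minimizers, which is therefore
stable for the Euler dynamics.

We call a critical value of $H$ \emph{passable} if it is isolated, and if the
critical points at that level are the translates of one unidirectional flow
$\Omega$ with three properties. Its fundamental Fourier coefficient is nonzero;
the kernel of the Hessian of $H$ at $\Omega$ is spanned by the translation mode;
and the Euler equation linearized at $\Omega$ has an eigenvalue with positive
real part. For the last property we use a case of a criterion of Lin \cite{Lin},
and we recall the argument.

\claim{Lemma 1}{Let the velocity profile $U$ be smooth, periodic and odd, with no
zero inside a half period. Suppose that $U''=-VU$ with $V$ smooth, even and
positive, and that $\av V>k^2$ for an allowed streamwise wave number $k>0$. Then
$U$ is linearly unstable.}

Indeed, the Rayleigh equation with wave speed $i\gamma$ is $(A-iD)\phi=0$, where
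\[
A=-\partial^2+k^2-\frac{VU^2}{U^2+\gamma^2},\qquad D=\frac{\gamma VU}{U^2+\gamma^2}.
\]
On odd functions $A\ge k^2$, because $U$ is the Dirichlet ground state of
$-\partial^2-V$ on a half period. If $\phi_e$ is even and
$(A+DA^{-1}D)\phi_e=0$, then $\phi=\phi_e+iA^{-1}D\phi_e$ is a solution. The
operator $A+DA^{-1}D$ is self-adjoint on even functions and is positive for
large $\gamma$. As $\gamma\to0$, its quadratic form on the constant $1$ tends to
$k^2-\av V<0$ by dominated convergence. Its lowest eigenvalue is continuous in
$\gamma$, so it vanishes for some $\gamma>0$. This proves Lemma 1.

Unidirectional flows are selected by
\begin{equation}
H_u=F+\Lambda(2\lambda_1E-1)^2,\qquad F=\tfrac12\|\omega\|^2-\lambda_1E\ge0,
\label{Hu}
\end{equation}
with $\Lambda$ large. Its critical points are $0$, with value $\Lambda$, and the
eigenfunctions with eigenvalue $\lambda_1(1+d)$, $d<4\Lambda$, normalized by
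$2\lambda_1E=1-d/(4\Lambda)$. The latter have the value $d/2-d^2/(16\Lambda)$,
which increases with $d$ and is less than $\Lambda$. The three lowest critical
values are thus $h_1=0<h_2<h_3$, and $h_n\to(\lambda_n/\lambda_1-1)/2$ as
$\Lambda\to\infty$. The minimizers form the set $\Gamma_u$ of translates of
$e_1$. At level $h_2$ we find the translates of a multiple $\Omega$ of $e_2$.
The Hessian there is $1-G$ plus a positive multiple of the projection on
$\Omega$, so its kernel is the translation mode. Lemma 1 applies with $V=1$ and
$k^2=\lambda_1<1$; this is the instability of \cite{MS}. Hence $h_2$ is passable.

To select dipoles, put $\mu=\lambda_2-\lambda_1$ and fix $\kappa>1/2$. Define $f$
by $f(0)=f'(0)=0$ and $f''(t)=3t^2\chi(t)$, where $0\le\chi\le1$ is a smooth even
cutoff equal to $1$ on $[-4,4]$. Then $0\le f(t)\le\min(t^4/4,Ct^2)$, and
$f(t)=t^4/4$ on $[-4,4]$. Let
\begin{equation}
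H_d=F+\mu J,\qquad J=\kappa\left[(2E-1)^2+2E^2-\tfrac43\av{f(\omega)}\right].
\label{Hd}
\end{equation}
For small $\mu$ this is of the form (\ref{H}). Its minimizers maximize, at their
energy, an entropy of the sinh-like type of \cite{BS}, with $a_4=4\mu\kappa/3$.
The threshold $\kappa=1/2$ is the bifurcation line found there. We need a precise
form of that picture, obtained by Lyapunov--Schmidt reduction as in \cite{CB}.

\claim{Lemma 2}{For $1<\delta<\delta_0(\kappa)$, $H_d$ has exactly two critical
values in $(-\infty,\mu/4]$. The upper one is $O(\mu^2)$ and is passable. The
lower one is the minimum. It is attained on the set $\Gamma_d$ of translates of
a dipole
\[
\sqrt{p_*}\,e_1+\sqrt{q_*}\,e_2+O(\mu),\qquad
p_*=\frac{4\kappa+1}{6\kappa},\quad q_*=\frac{2\kappa-1}{3\kappa}.
\]
Moreover $\|\omega\|^2<2\lambda_2E$ on $\Gamma_d$, and $H_d=O(\mu^2)$ on
$\Gamma_u$.}

The ratio $q_*/p_*$ takes every value in $(0,1)$, so the dipole can be as
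symmetric as one likes. To prove the lemma, note that $H_d\le\mu/4$ implies
$(\mu^{-1}-C)F+2\kappa E^2\le CE+1/4$. This sublevel set is thus bounded in
$L^2$, and by (\ref{H}) its critical points are bounded in $W^{2,2}$, uniformly
in $\mu$. Identify the tori by rescaling $x$. Write $\omega=z+w$, with $z$ in the
first two eigenspaces and $w$ orthogonal to them. The orthogonal part of
$H_d'=0$ is $w=-\mu(1-\lambda_1G)^{-1}P^\perp J'(z+w)$. For bounded $z$ and small
$\mu$ this is a contraction on a fixed ball of $W^{2,2}$. Its solution $w(z)$ is
smooth, is $O(\mu)$ together with its derivatives, and has the symmetries of $z$.
Critical points of $H_d$ and the kernels of their Hessians correspond to those of
$j_\mu(z)=H_d(z+w(z))/\mu$.

By translation invariance we may take $z=z_1e_1+z_2e_2$, and $j_\mu$ is even in
$z_1$ and in $z_2$. Put $p=z_1^2$ and $q=z_2^2$. Since
$\av{z^4}=\frac32(p+q)^2+3pq$, we get, in $C^2$ on the region $p+q\le4$,
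\begin{equation}
j_\mu=j+O(\mu),\qquad j=\frac q2+\kappa\left[(p+q-1)^2-pq\right].
\label{j}
\end{equation}
Outside this region $f\le t^4/4$ gives $j_\mu\ge j-O(\mu)>1$. As a function of
$(z_1,z_2)$, $j$ has four critical points up to signs. The origin has value
$\kappa$, and $(p,q)=(0,1-1/(4\kappa))$ has value $1/2-1/(16\kappa)$. Both values
exceed $3/8$. The point $(1,0)$ has value $0$ and Hessian
${\rm diag}(8\kappa,1-2\kappa)$. The point $(p_*,q_*)$ has value
$-(2\kappa-1)^2/(12\kappa)$ and a positive definite Hessian. The last two are
nondegenerate, so each persists as exactly one critical point of $j_\mu$.

By evenness the saddle keeps $z_2=0$. It is therefore an even flow
$\Omega(x)=e_1+O(\mu)$, whose Hessian vanishes only on the translation mode. Its
velocity $U$ is odd and $C^1$ close to a multiple of $\sin(x/\delta)$.
Differentiating the critical point equation gives $U''=-VU$, with
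\[
V=-\frac{\varphi'(E)}{s''(\Omega)}
=\frac{1-\mu-2\mu\kappa+O(\mu^2)}{1-4\mu\kappa\Omega^2},\qquad
\av V=1+(2\kappa-1)\mu+O(\mu^2)>1 .
\]
So Lemma 1 applies with $k=1$. Finally,
$\frac12\|\omega\|^2-\lambda_2E=-\mu p_*/2+O(\mu^2)$ on $\Gamma_d$, while $F=0$
and $J=O(\mu)$ on $\Gamma_u$. This proves Lemma 2.

We now turn to the SNS dynamics. The condensed regime is the set
\begin{equation}
\cC=\left\{\omega:\ L^{-1}\le\|\omega\|\le L,\quad
\|\omega\|^2\le2(\lambda_3-L^{-1})E\right\}.
\label{C}
\end{equation}
For large $L$ it only requires the energy to exceed about one half of the
maximum allowed by the enstrophy. Choose any amplitudes $R_u,R_d>0$. For
$i\in\{u,d\}$, let $N_i$ be the $L^2$ neighborhood of radius $\eta_0$ of
$R_i\Gamma_i$. We take $L$ large and then $\eta_0$ as small as we like, so that
$N_u$ and $N_d$ are disjoint subsets of $\cC$. Let $\tau_i$ be the hitting time
of $N_i$, and let $\Theta_i=\int_0^{\tau_i}1_\cC(\omega_t)\,dt$ be the time spent
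in the condensed regime before it. A bound with $\nu^{\pm o(1)}$ means that it
holds with $\nu^{\pm\theta}$, for every $\theta>0$, once $\nu$ is small enough.

\claim{Theorem}{Let $\eps=1$, $\kappa>1/2$ and $1<\delta<\delta_0(\kappa)$, and
assume (\ref{force}). For $i\in\{u,d\}$ the following hold as $\nu\to0$.\\
(i) Uniformly for $\omega_0\in\cC$,
$\PP(\tau_i\le\nu^{-1}\ln\nu^{-1})\ge\nu^{o(1)}$. For $\omega_0\in N_d$ one has
$\PP(\tau_u\le C/\nu)\ge c$.\\
(ii) If $\omega_0$ lies in the other neighborhood, then
$\PP(\tau_i\le t)\le C\nu t$ and
\[
c\,\nu^{-1}\le\EE\,\Theta_i\le\nu^{-1-o(1)} .
\]
The upper bound holds uniformly for all $\omega_0\in L^2$.\\
(iii) $\PP_S(N_i)\ge\nu^{o(1)}\PP_S(\cC)$. In particular
$\PP_S(N_d)=\nu^{o(1)}\PP_S(N_u)$.\\
(iv) If $B_1<\lambda_3B_0$, then for $L$ large $\PP_S(\cC)\ge c$, and
$\EE\,\tau_i\le\nu^{-1-o(1)}(1+\|\omega_0\|^4)$ for every $\omega_0$. Both mean
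switching times are then $\nu^{-1+o(1)}$, and both stationary weights are
$\nu^{o(1)}$.}

The proof uses a change of measure on the force, a classical tool for these
equations \cite{EMS,KS}. The point here is that the control follows the gradient
of an Euler invariant, so that it never has to oppose the nonlinear term. Let
$H$ be as in (\ref{H}), let $b$ be the Fourier multiplier $b_\bk$, and put
$g=\|bH'(\omega)\|$. For $M>0$, Girsanov's theorem gives a law $\QQ$ under which
(\ref{sns}) has the extra drift $-\nu Mb^2H'/g$, taken to be zero when $g=0$. The
drift added to $(\beta_\bk)$ has square norm at most $\nu M^2/(2\eps^2)$. By the
Cauchy--Schwarz inequality, any event $\mathcal A$ determined by time $t$
satisfies
\begin{equation}
\QQ(\mathcal A)^2\le\PP(\mathcal A)\exp\left[\nu M^2t/(2\eps^2)\right].
\label{gir}
\end{equation}
The same holds conditionally on the past, for any time interval of length $t$.
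In It\^o's formula the advection term drops out. Under $\QQ$ we get
\begin{equation}
dH=\nu\,\mathcal D\,dt+\text{martingale},\qquad
\mathcal D=\av{H'\Delta\omega}-Mg+O(\eps^2),
\label{ito}
\end{equation}
where the last term is uniform on sublevel sets. By (\ref{force}) and
interpolation,
\begin{equation}
\|H'\|\le Cg^\alpha\|\nabla H'\|^{1-\alpha},\qquad\alpha=1/(m+1).
\label{interp}
\end{equation}

We descend $H$ in steps. Suppose that $h-\ell<H(\omega_0)\le h$. For a rate
$r>0$ put $t_*=12\ell/(\nu r)$. Let $\sigma$ be the smaller of $t_*$ and the exit
time of $H$ from $(h-\ell,h+\ell)$. Assume that
\begin{equation}
\EE_\QQ H(\omega_\sigma)\le H(\omega_0)-\nu r\,\EE_\QQ\sigma+\ell/2 ,
\label{drift}
\end{equation}
which is true if $\mathcal D\le-r$ between these two levels. Then
$2\ell\,\QQ(\text{exit at the top})+\nu r\,\EE_\QQ\sigma\le3\ell/2$. An exit at
the top has probability at most $3/4$, and $\sigma=t_*$ has probability at most
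$1/8$. With (\ref{gir}) we obtain, for every $\omega_0$ with $H(\omega_0)\le h$,
\begin{equation}
\PP\left(H\le h-\ell\ \text{ by time }\ \frac{12\ell}{\nu r}\right)
\ge\frac1{64}\exp\left(-\frac{6M^2\ell}{r\eps^2}\right).
\label{step}
\end{equation}
Successive steps are joined by the strong Markov property.

\claim{Lemma 3}{Let $h_-<h_+$, let $[h_-,h_+]$ contain no critical value of $H$,
and fix $R_0>0$. For $\eps\le1/R_0$, the flow goes from $H\le h_+$ to $H\le h_-$
within time $C/\nu$ with probability at least $e^{-C/\eps^2}$. For $\eps=1$ and
$R,R'\ge R_0$, it goes from $H(\omega/R)\le h_+$ to $H(\omega/R')\le h_-$ within
time $C(1+|\ln(R/R')|)/\nu$ with probability at least $e^{-C\max(R,R')^2}$.}

By (PS), $\|H'\|\ge c$ when $H$ lies in a slightly larger interval. There
$\av{H'\Delta\omega}=-\av{s''|\nabla\omega|^2}-\varphi'(E)\|\omega\|^2
\le-c\|\nabla\omega\|^2+C$. Hence $\mathcal D\le-1$ if $\|\nabla\omega\|$ exceeds
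a fixed constant. Otherwise $\|\nabla H'\|\le C$, so $g\ge c$ by (\ref{interp}),
and again $\mathcal D\le-1$ for a large fixed $M$. Finitely many steps
(\ref{step}) give the first claim. By scaling, it applies to $H(\omega/R)$ with
$\eps=1/R$. Now $H(\omega)\le h_-$ implies $H(t\omega)\le h_+$ for all $t$ in a
fixed neighborhood of $1$. We can therefore repeat the first claim along a
geometric sequence of amplitudes from $R$ to $R'$. The sum of their squares is at
most $C\max(R,R')^2$, which proves Lemma 3.

Next let $h_*$ be a passable critical value, and let $\Gamma$ be the set of
translates of the corresponding flow $\Omega$. We write it as $\Omega(x)$; for a
function of $y$ the two coordinates exchange roles. Choose $h_0>0$ such that
$\cS=\{|H-h_*|\le3h_0\}$ contains no other critical point. For $\omega\in\cS$ let
$\Omega_\omega$ be a nearest point of $\Gamma$ in $L^2$, chosen measurably. Put
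$w=\omega-\Omega_\omega$, $d_0=\|w\|$ and $d_1=\|\nabla w\|$.

We claim that $d_0\le C\|H'\|$ on $\cS$. If not, take a sequence with
$\|H'\|/d_0\to0$. By (PS), $d_0\to0$, and after translations
$\Omega_\omega=\Omega$. The unit vectors $z=w/d_0$ are orthogonal to
$\partial_x\Omega$. Subtract $H'(\Omega)=0$ from (\ref{H}) and divide by $d_0$.
Along a subsequence, compactness of $G$ shows that
$z\int_0^1s''(\Omega+tw)\,dt$ converges in $L^2$. The integral is bounded below
and tends to $s''(\Omega)$ in measure, so $z$ converges in $L^2$. The limit is a
unit vector in the kernel of the Hessian that is orthogonal to the translation
mode. This is a contradiction.

Again from (\ref{H}), $\|\nabla H'-s''(\omega)\nabla w\|\le Cd_0$. Thus
$\|\nabla H'\|\le Cd_1$, and (\ref{interp}) yields
\begin{equation}
d_0\le Cg^\alpha d_1^{1-\alpha},\qquad
d_1^2+g\ge c\,d_0^{2/(1+\alpha)}\ge c\,|H-h_*|^{1/(1+\alpha)},
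\label{loj}
\end{equation}
where we used $|H-h_*|\le Cd_0^2$. This is an inequality of \L ojasiewicz type.
We also get $\av{H'\Delta w}\le-cd_1^2+Cd_0^2$. Since $\Omega$ is smooth,
(\ref{force}) gives
$\av{H'\Delta\Omega_\omega}\le g\|b^{-1}\Delta\Omega\|\le Cg$. The term $Cd_0^2$
is absorbed by (\ref{loj}), Young's inequality and the boundedness of $g$. Hence
on $\cS$
\begin{equation}
\mathcal D\le-c\,d_1^2-(M-C)g+C\eps^2 .
\label{near}
\end{equation}

On $\Gamma$ the first two terms vanish, whereas the It\^o term does not, and no
choice of $M$ makes (\ref{near}) negative. The next lemma shows that the flow
cannot remain there. For a finite dimensional saddle, escape in logarithmic time
goes back to Kifer \cite{Kifer}. Here the perturbation is controlled only on time
average, and advection is not a bounded perturbation. From now on $\nu\to0$ and
$\eps\to0$, with $\eps^2\ln\nu^{-1}$ tending to a positive finite limit.

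\claim{Lemma 4}{There is $C_1$ with the following property. Put
$T=C_1\ln\nu^{-1}$. For every $K\ge1$ there is $\eta>0$ such that, uniformly for
$\omega_0\in\cS$, the $\PP$-probability of the trapping event
\[
\omega_t\in\cS\ \text{ on }[0,T],\qquad
\int_0^Td_1^2\,dt\le K,\qquad\int_0^Tg\,dt\le\eta
\]
tends to zero.}

We first fix the position of the saddle. On the trapping event, (\ref{loj}) and
H\"older's inequality bound $\int_0^Td_0^{2/(1+\alpha)}dt$ by
$C\eta^{2\alpha/(1+\alpha)}K^{(1-\alpha)/(1+\alpha)}$. As $d_0$ is bounded,
$\int_0^Td_0^2\,dt\le\eta'$, where $\eta'<1$ can be made as small as needed by
the choice of $\eta$. Consider $Z(t)=\av{\omega_te^{-ix/\delta}}$. Advection
contributes $\av{\omega\,\bv\cdot\nabla e^{-ix/\delta}}$ to its derivative. This
is $O(d_0^2)$: the flow $\Omega_\omega$ has no velocity along $x$, and the $x$
velocity of $w$ has zero mean in $y$. Viscosity changes $Z$ by $O(\nu T)$. The
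force changes it by at most $\eta'$ on $[0,T]$, except on an event of vanishing
probability, which we remove from the trapping event. Thus
$|Z(t)-Z(0)|\le C\eta'$.

Take the element of $\Gamma$ whose fundamental coefficient is nearest to $Z(0)$.
It depends only on $\omega_0$, and by homogeneity of the force we may assume that
it is $\Omega$. Its fundamental coefficient is within $2(d_0+C\eta')$ of that of
$\Omega_\omega$. Since this coefficient is nonzero and $\Omega$ is smooth,
\begin{equation}
\|\omega-\Omega\|\le C(d_0+\eta'),\qquad
\|\nabla(\omega-\Omega)\|\le C(d_1+\eta')\qquad\text{on }[0,T].
\label{fixed}
\end{equation}

We study the linearized Euler operator
$\cL\xi=-U\partial_y\xi-\bv_\xi\cdot\nabla\Omega$ on $L^{4/3}$, where $\bv_\xi$
is the velocity of the vorticity $\xi$ (compare \cite{BGS}). It is a compact
perturbation of the generator of a group of isometries, so $e^{t\cL}$ has
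essential spectral radius $1$ \cite{EN}. Let $\gamma_0>0$ be the largest real
part of an eigenvalue, and let $\Pi$ be the finite rank spectral projection for
the eigenvalues with this real part. There are $0<\gamma_1<\gamma_2<\gamma_0$
such that $e^{-\gamma_1t}\|e^{t\cL}(1-\Pi)\|\to0$ \cite{EN}. The range of $\Pi$
has a Euclidean norm $|\cdot|$ for which
${\rm Re}(\cL\xi,\xi)\ge\gamma_2|\xi|^2$.

On functions proportional to $e^{iny}$, the adjoint is
$\cL^*\phi=in[U\phi+G(\phi\,\partial_x\Omega)]$, which is bounded on every
Sobolev space. Since $\gamma-inU$ does not vanish for ${\rm Re}\,\gamma>0$, the
generalized eigenfunctions in the range of $\Pi^*$ are smooth. They involve
finitely many $n$. So the functions
$\phi_{\bk,\tau}=e^{-\gamma_1\tau}e^{\tau\cL^*}(1-\Pi^*)e_\bk$ are smooth, and
they tend to zero in $L^4$ as $\tau\to\infty$. By compactness of
$\xi\mapsto\bv_\xi$ there are $N$ and $C_2$ such that
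\begin{equation}
\|\bv_\xi\cdot\nabla\Omega\|_{4/3}\le\frac{\gamma_1}2\|\xi\|_{4/3}
+C_2\sum_{|\bk|\le N}|\av{\xi\phi_{\bk,0}}|+C|\Pi\xi| .
\label{compact}
\end{equation}
Choose $\tau_0$ with $C_2\sum_{|\bk|\le N}\|\phi_{\bk,\tau_0}\|_4\le\gamma_1/2$,
and put
\[
n_1=|\Pi\xi|,\qquad
n_2=\|\xi\|_{4/3}+C_2\sum_{|\bk|\le N}\int_0^{\tau_0}
|\av{\xi\phi_{\bk,\tau}}|\,d\tau .
\]
The norm $n_2$ is equivalent to $\|\xi\|_{4/3}$.

Fix a wave vector $\bk_0$ with $\Pi e_{\bk_0}\ne0$. Write
$\beta_{\bk_0}(t)=\zeta\min(t,1)+\tilde\beta(t)$, where $\zeta=\beta_{\bk_0}(1)$
is a standard Gaussian variable independent of $\tilde\beta$. Freeze all the
noise except $\zeta$. Suppose that two values $\zeta\ne\hat\zeta$ both give
trapped solutions, $\omega$ and $\hat\omega$. The difference
$\xi=\omega-\hat\omega$ starts from zero and satisfies
\begin{equation}
\partial_t\xi=\cL\xi-\bv_{\omega-\Omega}\cdot\nabla\xi
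-\bv_\xi\cdot\nabla(\hat\omega-\Omega)+\nu\Delta\xi
+a\,1_{[0,1]}(t)\,e_{\bk_0},
\label{diff}
\end{equation}
with $a=\eps\sqrt{2\nu}\,b_{\bk_0}(\zeta-\hat\zeta)$. Put
$a_0=\|\omega-\Omega\|+\|\hat\omega-\Omega\|+\nu$, and define $a_1$ in the same
way with gradients. By (\ref{fixed}), on any subinterval of $[0,T]$ of length
$t$, and for small $\nu$,
\begin{equation}
\int a_0\le C\sqrt{\eta'}\,(1+t),\qquad\int a_1\le C\sqrt{Kt}+C\eta't .
\label{abounds}
\end{equation}

The exponent $4/3$ is chosen because $\|\bv_\xi\|_4\le C\|\xi\|_{4/3}$.
Advection and diffusion do not increase $\|\xi\|_{4/3}$, so
\[
\frac d{dt}\|\xi\|_{4/3}\le\|\bv_\xi\cdot\nabla\Omega\|_{4/3}
+Ca_1\|\xi\|_{4/3}+C|a|1_{[0,1]} .
\]
Against a fixed smooth test function, the three middle terms on the right of
(\ref{diff}) are $O(a_0\|\xi\|_{4/3})$, by integration by parts. Moreover
$\cL^*\phi_{\bk,\tau}=(\partial_\tau+\gamma_1)\phi_{\bk,\tau}$. When we
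differentiate $n_2$, the term $\partial_\tau$ integrates to boundary values. The
one at $\tau=0$ cancels the sum in (\ref{compact}), and the one at $\tau_0$ is at
most $\gamma_1\|\xi\|_{4/3}/2$. We obtain
\begin{equation}
\dot n_2\le(\gamma_1+Ca_1)n_2+Cn_1+C|a|1_{[0,1]},\qquad
\dot n_1\ge\gamma_2n_1-Ca_0n_2\quad(t>1).
\label{cone}
\end{equation}

On $[0,1]$, Gronwall's lemma gives $n_2\le C_K|a|$. Duhamel's formula then gives
\[
\Pi\xi(1)=a\,\cL^{-1}(e^{\cL}-1)\Pi e_{\bk_0}+O\big(C_K\sqrt{\eta'}\,|a|\big).
\]
The operator $\cL^{-1}(e^\cL-1)$ is invertible on the range of $\Pi$. For small
$\eta'$ we thus have $n_1(1)\ge c|a|$, and the ratio $\rho=n_2/n_1$ satisfies
$\rho(1)\le C_K$. As long as $\rho\le\rho_*$, (\ref{cone}) implies
\[
\dot\rho\le(\gamma_1-\gamma_2+Ca_1+C\rho_*a_0)\rho+C .
\]
If $\rho_*\ge1$ and $\rho_*\sqrt{\eta'}$ is small enough, (\ref{abounds}) bounds
the integral of $Ca_1+C\rho_*a_0$ over any interval of length $t$ by
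$(\gamma_2-\gamma_1)t/2+CK$. Hence $\rho\le e^{CK}(C_K+C)$. We choose $\rho_*$
equal to twice this bound, and then $\eta'$ small. By continuity
$\rho\le\rho_*$ on all of $[1,T]$. Therefore
$\dot n_1\ge(\gamma_2-C\rho_*a_0)n_1$, and $n_1(T)\ge c|a|e^{\gamma_2T/2}$.

But $n_1(T)\le C$, since both solutions remain in $\cS$. With $C_1=2/\gamma_2$
this forces $|a|\le C\nu$, that is, $|\zeta-\hat\zeta|\le C\sqrt\nu/\eps$. The
trapped values of $\zeta$ thus lie in an interval of vanishing length, whatever
the frozen noise. Integrating over the latter proves Lemma 4.

\claim{Lemma 5}{For $\nu$ small enough, the flow goes from $H\le h_*+h_0$ to
$H\le h_*-h_0$ within time $C/\nu$ with probability at least $e^{-C/\eps^2}$. The
constant $C$ does not depend on the limit of $\eps^2\ln\nu^{-1}$.}

Put $\ell_*=\eps^{2+\alpha}$. Since $\ell_*^{1/(1+\alpha)}\gg\eps^2$, (\ref{loj})
and (\ref{near}) with a fixed large $M$ give
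$\mathcal D\le-c|H-h_*|^{1/(1+\alpha)}$ wherever $|H-h_*|\ge\ell_*/2$ in $\cS$.
We use (\ref{step}) with $\ell=|h-h_*|/2$ and $r=c\,\ell^{1/(1+\alpha)}$. This
brings $H$ from $h_*+h_0$ to $h_*+\ell_*$, and later from $h_*-\ell_*$ to
$h_*-h_0$. There are $O(\ln\eps^{-1})$ steps, and $\sum\ell/r$ is bounded by a
convergent geometric series. These steps take time $C/\nu$ and succeed with
probability at least $e^{-C/\eps^2}$.

There remains the step with $h=h_*+\ell_*$ and $\ell=2\ell_*$, for which we take
$r=\eps^2$. Choose $K$ so that $cK/(2T)\ge(C+1)\eps^2$, where $c,C$ are the
constants of (\ref{near}). As $\eps^2T$ is bounded, $K$ is independent of $\nu$.
Take $\eta$ from Lemma 4, and a new $M$ with $(M-C)\eta\ge cK$. Cut time into
windows $[nT,(n+1)T]$. We have $\nu M^2T/\eps^2\to0$. So by Lemma 4 and
(\ref{gir}), on $\{\sigma>nT\}$ the conditional $\QQ$-probability of being
trapped in the $n$th window is at most $1/2$. Each window that ends by time
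$\sigma$ and is not trapped contributes at least $cK$ to
$\int[cd_1^2+(M-C)g]\,dt$. The mean number of such windows is at least
\[
\sum_{n\ge0}\Big[\tfrac12\QQ(\sigma>nT)-\QQ\big(nT<\sigma<(n+1)T\big)\Big]
\ge\frac{\EE_\QQ\sigma}{2T}-1 .
\]
By (\ref{ito}) and (\ref{near}),
$\EE_\QQ H(\omega_\sigma)\le H(\omega_0)-\nu\eps^2\EE_\QQ\sigma+\nu cK$. This
gives (\ref{drift}), because $\nu\ll\ell_*$. By (\ref{step}), the step takes time
at most $24\eps^\alpha/\nu$ and succeeds with probability at least
$\exp(-12M^2\eps^{\alpha-2})/64$. For small $\nu$ this exceeds $e^{-1/\eps^2}$,
whatever the fixed value of $M$. Lemma 5 follows.

We can now prove the theorem. Let $\eps=1$ and $\omega_0\in\cC$, and put
$R_1^2=2\lambda_1E(\omega_0)\in[c,C]$. Then
\[
H_u(\omega_0/R_1)=\frac12\left(\frac{\|\omega_0\|^2}{2\lambda_1E}-1\right)
\le\frac12\left(\frac{\lambda_3-L^{-1}}{\lambda_1}-1\right),
\]
which is less than $h_3$ if $\Lambda$ is large. Fix $\theta>0$ and put
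$R=(\theta\ln\nu^{-1})^{1/2}$. Lemma 3, used on an interval inside $(h_2,h_3)$,
raises the amplitude from $R_1$ to $R$. The rescaled flow has parameters
$(\nu/R,1/R)$, to which Lemma 5 applies. Lemmas 3 and 5 take $H_u(\omega/R)$
through $h_2$, and then below any prescribed positive level.

To reach $N_u$, we lower the amplitude to $R_u$ by Lemma 3. To reach $N_d$, we
choose the prescribed level so small that it implies $H_d(\omega/R)\le\mu/8$.
This is possible by the last assertion of Lemma 2. Lemmas 2, 3 and 5 then take
$H_d(\omega/R)$ through the saddle and as near its minimum as we wish. Lemma 3
lowers the amplitude to $R_d$. In both cases we arrive in any prescribed set
$\{H_i(\omega/R_i)\le\min H_i+h\}$ with $h>0$. The total time is at most
$C\nu^{-1}\ln R\le T_\nu:=\nu^{-1}\ln\nu^{-1}$. The probability is at least
\[
p_\nu:=e^{-CR^2}=\nu^{C\theta},
\]
with $C$ independent of $\theta$. This proves the first part of (i). If
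$\omega_0\in N_d$, Lemma 2 shows that $H_u(\omega_0/R_1)\le h_2-c$ for large
$\Lambda$ and small $\eta_0$. Lemma 3 with bounded amplitudes then gives the
second part.

Without control, $H_i(\omega/R_i)$ has, on any sublevel set, a drift at most
$C\nu$ and a quadratic variation at most $C\nu t$. By Doob's inequality, for fixed
$h<h'$,
\begin{equation}
\PP\big(H_i(\omega/R_i)\text{ goes from }\le h\text{ to }h'
\text{ by time }t\big)\le C\nu t .
\label{stay}
\end{equation}
For small $\eta_0$ we can choose these levels so that the lower sublevel set
contains $N_i$, while the upper one lies in $\cC$ and misses the other
neighborhood. This gives the first two bounds of (ii). For the last one, start an
attempt of duration $T_\nu$ at the first entrance in $\cC$, and again at the
first entrance after each failure. The mean number of attempts is at most
$1/p_\nu$, so $\EE\,\Theta_i\le T_\nu/p_\nu$.

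For (iii), choose the levels in (\ref{stay}) so that both sublevel sets lie in
$N_i$. After reaching the lower one, the flow stays in $N_i$ for a time $c/\nu$
with probability at least $1/2$. The mean time spent in $N_i$ by the stationary
flow during $[0,T_\nu+c/\nu]$ therefore satisfies
$(T_\nu+c/\nu)\PP_S(N_i)\ge\PP_S(\cC)\,p_\nu\,c/(2\nu)$.

For (iv), put $F_3=\frac12\|\omega\|^2-\lambda_3E$ and
$c_0=(\lambda_3B_0-B_1)/(2\lambda_3)>0$. Mode by mode, one has
$\|\nabla\omega\|^2-\lambda_3\|\omega\|^2\ge2\lambda_3F_3$. So the drift of $F_3$
is at most $-2\lambda_3\nu(F_3+c_0)$. The drift of $\|\omega\|^4$ is at most
$\nu(C-c\|\omega\|^4)$. For small $c_1>0$ and large $C_3$, the function
$Y=F_3+c_1\|\omega\|^4+C_3$ is nonnegative. Its drift is at most $-c\nu$ when
$F_3\ge-c_0/2$, and also when $\|\omega\|$ is large. The remaining set is
contained in $\cC$ for large $L$. Hence the drift of $Y$ is at most
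$\nu(-c+C1_\cC)$. Stopping at $\tau_i$ gives
$c\,\EE\,\tau_i\le Y(\omega_0)/\nu+C\,\EE\,\Theta_i$, and averaging over long
times gives $\PP_S(\cC)\ge c/C$. With (ii) and (iii) this completes the proof.

The theorem confirms, up to a factor $\nu^{o(1)}$, the time scale suggested by
the simulations of \cite{BS}. In viscous units, the lifetime of either state can
grow neither exponentially nor like a power of the Reynolds number. This does not
contradict \cite{Xu}, where the force is band limited and the Reynolds number is
moderate. It shows that the exponential growth seen there cannot be the
asymptotic law once a tail as in (\ref{force}) is present. Some such assumption
is needed, since a force that depends only on $x$ keeps a flow $\omega(x)$
unidirectional forever.

We stress what has not been proved. We have not shown that the stationary measure
is bimodal, or that it concentrates on steady flows. The constants may be very
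large, and $\delta_0$ is not explicit. Our paths pass through amplitudes that
diverge slowly as $\nu\to0$, and they need not be the typical transition paths.
For $B_1\ge\lambda_3B_0$ we do not prove that the condensate forms; statements
(i)--(iii) hold for every spectrum (\ref{force}), but they measure times and
weights relative to $\cC$. Finally, the proof uses the viscous control of
$\nabla\omega$, so it does not cover the limit in which Rayleigh friction
dominates viscosity. Removing the factor $\nu^{o(1)}$ would require more
information on how the flow returns to an unstable unidirectional state after
leaving it.

\end{document}
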